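\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{convention}[theorem]{Convention}
\newtheorem*{mtheorem*}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{summary*}{Summary}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\calb}{\mathcal{B}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\FS}{\mathit{FS}}
\newcommand{\Fl}{\mathit{Fl}}
\newcommand{\bd}{{\mathbf d}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Prob}{Prob}
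\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}

\title{Long covers for amenable actions of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a discrete group of matrices over a finite product of local
fields, for instance $\GL_n(\IZ)$. We show that every free, uniformly amenable
Borel action of $\Gamma$ is hyperfinite, and that every free amenable action of
$\Gamma$ on a finite dimensional compact metrizable space has finite dynamic
asymptotic dimension. The proof uses long and thin covers of a flow space
associated to a flag.
\end{abstract}

\maketitle

\section*{Introduction}

A Borel equivalence relation is \emph{hyperfinite} if it is an increasing union
of Borel equivalence relations with finite classes. By~\cite{CFW} an amenable
countable relation becomes hyperfinite once a null set is discarded. It is a
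basic open problem whether the null set is needed, see~\cite{JKL}. The problem
has a topological counterpart. Free actions of finite dynamic asymptotic
dimension are amenable~\cite{GWY}, and one would like to know when the converse
holds. We settle both questions for free actions of discrete linear groups on
compact spaces. The definitions are recalled at the end of this introduction.

\begin{mtheorem*}
Let $k_1,\dots,k_r$ be local fields and $G=\prod_v\GL_n(k_v)$. There is a number
$N$ such that the following holds for every discrete subgroup $\Gamma$ of $G$.
\begin{enumerate}[(i)]
\item Every free, uniformly amenable Borel action of $\Gamma$ has Borel
asymptotic dimension less than $N$. In particular, its orbit equivalence relation
is hyperfinite.
\item Every free amenable action of $\Gamma$ on a finite dimensional compact
metrizable space $Z$ has dynamic asymptotic dimension less than $N(\dim Z+1)$.
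\end{enumerate}
\end{mtheorem*}

This applies to all lattices in linear Lie groups and to all subgroups of
$\GL_n(\IZ)$. It also applies to every finitely generated linear group over a
global field, since such a group lies in $\GL_n$ of a ring of $S$-integers.

\begin{corollary}\label{cor:equiv}
For a free continuous action of $\Gamma$ on a compact metrizable space the
following are equivalent: the action is amenable; it has finite Borel asymptotic
dimension; it is hyperfinite; it is hyperfinite almost everywhere for every
quasi-invariant probability measure.
\end{corollary}

\begin{corollary}\label{cor:flags}
The action of $\GL_n(\IZ)$ on the manifold of complete flags in $\IR^n$ is
hyperfinite.
\end{corollary}

By~\cite[Theorem~8.6]{GWY} the crossed products $C(Z)\rtimes\Gamma$ arising
in~(ii) have finite nuclear dimension. We do not treat arbitrary countable
groups, nor Borel actions that are amenable but not known to be uniformly so.

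The closest earlier result known to us is due to Naryshkin and
Vaccaro~\cite{NV2}. They isolated the uniform version of amenability and showed
that it implies hyperfiniteness for treeable relations, in particular for free
actions of virtually free groups. No treeing is at hand for groups such as
$\mathrm{SL}_3(\IZ)$ or $F_2\times F_2$. For many solvable groups, among them the
polycyclic ones, free actions have finite Borel asymptotic dimension by work of
Conley, Jackson, Marks, Seward and Tucker-Drob~\cite{CJMST}. The action of a
hyperbolic group on its own boundary is treated in~\cite{MS,NV1}.

Our use of a flow parallels the work of Bartels and L\"uck on
$\operatorname{CAT}(0)$-groups~\cite{BL}. To find a cover that is long in the
direction of a finite subset $S$ of the group, they map to a flow space. The flow
turns the moves by $S$ into moves that are bounded along the flow and very small
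across it. So a cover that is long and thin suffices. Such covers are constructed
in~\cite{BLR,KR}. Two things change in our setting. First, the flow space is not
cocompact, so the thickness of the cover must not depend on how far we have
flowed. Second, an amenable action maps neither to a flow space nor to a boundary.
It has only almost equivariant maps to infinite dimensional spaces of measures.

In Section~\ref{sec:perm} we collect permanence properties of long covers.
Section~\ref{sec:flow} introduces the flow space and contains the flow estimate.
In Section~\ref{sec:thin} we deal with the first difficulty. The merging of sets
at rapidly changing scales used there is modelled on the union theorems for
asymptotic dimension in~\cite{BD,CJMST}. Section~\ref{sec:measures} prepares for
the second difficulty. It contains a quantitative form of the dichotomy for
measures on projective space due to Furstenberg, which Zimmer used to reduce
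amenable measurable cocycles, see~\cite[Chapter~3]{Zi}. In
Section~\ref{sec:amenable} we refine a flag inductively until the flow space can
be used, and in Section~\ref{sec:proof} we deduce the results stated above.

\subsection*{Conventions}
A \emph{$\Gamma$-space} is a separable metrizable space with an action of the
countable group $\Gamma$ by homeomorphisms. A \emph{$\Gamma$-map} is continuous
and equivariant. The letter $S$ always denotes a finite symmetric subset of
$\Gamma$ containing $1$. We give $\Prob(\Gamma)$ the $\ell^1$-metric, and spaces
of measures on compact spaces the weak$^*$ topology. In a zero dimensional
separable metrizable space there is a clopen set between any closed set and any
open set containing it. For this and other facts from dimension theory
see~\cite[Chapter~1]{En}.

\subsection*{Amenable actions and $S$-long covers}

\begin{definition}[Uniformly amenable]
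A $\Gamma$-space $\Omega$ is \emph{uniformly amenable} if for all $S$ and $\e>0$
there is a continuous map $\omega\mapsto m_\omega\in\Prob(\Gamma)$ with
$\|m_{s\omega}-sm_\omega\|_1\le\e$ for all $s\in S$, $\omega\in\Omega$. For an
action on a standard Borel space we ask for Borel maps instead.
\end{definition}

For compact $\Omega$ this is the usual notion of an amenable action. A space with
a $\Gamma$-map to a uniformly amenable space is uniformly amenable.

\begin{definition}[Dimension of a free action]
A subset $U$ is \emph{$S$-bounded} if there is a finite set $F\subseteq\Gamma$
such that $\omega_l\in F\omega_0$ whenever $\omega_0,\dots,\omega_l\in U$ and
$\omega_{j+1}\in S\omega_j$ for all $j<l$. A free action has \emph{Borel}
(respectively \emph{dynamic}) \emph{asymptotic dimension} less than $N$ if for
every $S$ the space is covered by $N$ Borel (respectively open) $S$-bounded sets.
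\end{definition}

\begin{definition}[$S$-long cover]
Let $\Omega$ be a $\Gamma$-space, $I$ a $\Gamma$-set with finite stabilizers, and
$(O_i)_{i\in I}$ a family of open subsets of $\Omega$. The family is
\emph{$S$-long at $\omega$} if there is $i\in I$ with $s\omega\in O_{si}$ for all
$s\in S$. It is an \emph{$S$-long cover} if this holds at every point. Its
\emph{multiplicity} is the largest number of indices $i$ for which the $O_i$ have
a common point. It is \emph{finite} if almost all $O_i$ are empty. We write
$\mult(\Omega)\le N$ if for every $S$ there is an $S$-long cover of multiplicity
at most $N$.
\end{definition}

The sets $\{(g,\omega)\mid g^{-1}\omega\in O_{g^{-1}i}\}$ then form an invariant
open cover of $\Gamma\times\Omega$ in which each $gS\times\{\omega\}$ lies in one
member. This is the form in which long covers appear in~\cite{BLR}.

\section{Permanence properties of long covers}\label{sec:perm}

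\begin{summary*}
Long covers can be pulled back, pushed along finite-to-one maps, and assembled
from invariant subspaces. This lets us work on zero dimensional spaces, where
greedy constructions are locally constant. Lemma~\ref{lem:convert} turns long
covers into bounds on dimension.
\end{summary*}

\begin{lemma}\label{lem:perm}
\begin{enumerate}[(i)]
\item If there is a $\Gamma$-map $\Omega\to\Omega'$, then
$\mult(\Omega)\le\mult(\Omega')$.
\item If $\Omega'\to\Omega$ is an open surjective $\Gamma$-map whose fibers have
at most $k$ points, then $\mult(\Omega)\le k\cdot\mult(\Omega')$.
\item If $\Omega$ is the union of invariant subspaces $\Omega_1,\dots,\Omega_k$,
then $\mult(\Omega)\le\sum_j\mult(\Omega_j)$.
\item Let $W$ be a compact metric $\Gamma$-space with $\mult(W)\le N$. For every
$S$ there are $\eta>0$ and a finite family $(O_i)$ of multiplicity at most $N$
such that every $w\in W$ has an index $i$ with $B_\eta(sw)\subseteq O_{si}$ for
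all $s\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) take preimages and for (ii) take images.

(iii) Fix a metric on $\Omega$. As in~\cite[Section~4]{BL}, extend a relatively
open set $O\subseteq\Omega_j$ to the open set
\[
\widehat O=\{\omega\mid \dist(\omega,\Omega_j-O)>\dist(\omega,\Omega_j)\}
\supseteq O .
\]
If $\omega$ lies in finitely many sets $\widehat O$, then a point of $\Omega_j$
that nearly realizes $\dist(\omega,\Omega_j)$ lies in all the corresponding sets
$O$. So extension does not increase multiplicity. The extension of an $S$-long
cover of $\Omega_j$ is $S$-long at the points of $\Omega_j$. Take the disjoint
union of the $k$ extended families.

(iv) Start with an $S$-long cover. By compactness a finite set $I_1$ of indices
suffices to witness that it is $S$-long. The function
$w\mapsto\max_{i\in I_1}\min_{s\in S}\dist(sw,W-O_{si})$ is positive and
continuous, so it is bounded below by some $\eta>0$. Replace $O_i$ by the empty
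set for $i\notin SI_1$.
\end{proof}

\begin{lemma}\label{lem:urysohn}
A $\Gamma$-space of dimension at most $d$ is the union of $d+1$ invariant
subspaces of dimension at most zero.
\end{lemma}

\begin{proof}
Choose a countable basis whose members have boundaries of dimension at most
$d-1$. The union of all translates of these boundaries is invariant. It has
dimension at most $d-1$ by the countable sum theorem, and its complement has
dimension at most zero. Proceed by induction.
\end{proof}

Let $\Omega$ be a free zero dimensional $\Gamma$-space. We identify the set of
pairs $(\omega,\gamma\omega)$ with the space $\Gamma\times\Omega$. A \emph{clopen
graph} on a clopen subset of $\Omega$ is a symmetric, irreflexive, clopen set of
such pairs that involves only finitely many $\gamma$. The next lemma is the clopen
version of a standard fact from~\cite{KST}.

\begin{lemma}\label{lem:greedy}
A clopen graph has a clopen maximal independent set. If its degrees are at most
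$\Delta$, it has a locally constant proper coloring with $\Delta+1$ colors.
\end{lemma}

\begin{proof}
By freeness every vertex has an independent clopen neighborhood. So the vertex
set has a countable partition into independent clopen sets. Go through these sets
in order. Accept a vertex if none of its neighbors has been accepted;
respectively, give it the least color not yet used by a neighbor. On each set of
the partition the decision is locally constant.
\end{proof}

\begin{lemma}\label{lem:universal}
There is a free compact zero dimensional $\Gamma$-space $Z_0$ to which every free
zero dimensional $\Gamma$-space admits a $\Gamma$-map.
\end{lemma}

\begin{proof}
For each $S$ let $Z_S$ be the space of maps $c\colon\Gamma\to\{1,\dots,|S|\}$ with
$c(g)\ne c(gs)$ for all $g\in\Gamma$ and $s\in S-\{1\}$. No element of $S-\{1\}$
fixes a point of $Z_S$, so $Z_0=\prod_SZ_S$ is free. Lemma~\ref{lem:greedy} gives
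a locally constant coloring $\kappa$ of a given space with
$\kappa(s\omega)\neq\kappa(\omega)$ for $s\in S-\{1\}$. Map $\omega$ to
$(g\mapsto\kappa(g^{-1}\omega))\in Z_S$.
\end{proof}

\begin{lemma}\label{lem:convert}
Suppose that the free $\Gamma$-space $\Omega$ has a finite $S$-long cover of
multiplicity at most $N$ for every $S$. Then for every $S$ it is covered by $N$
Borel $S$-bounded sets. If $\Omega$ is compact, these sets can be chosen open.
\end{lemma}

\begin{proof}
Let $L=2N+1$ and let $(O_i)$ be a finite $S^L$-long cover of multiplicity at most
$N$. There are Borel functions $\varphi_i\colon\Omega\to[0,1]$ vanishing outside
$O_i$ such that every $\omega$ has an index $i$ with $\varphi_{gi}(g\omega)=1$ for
all $g\in S^L$. Indeed, characteristic functions will do. In the compact case we
take the continuous functions $\min\{1,\dist(\cdot,\Omega-O_i)/\eta\}$ with $\eta$
from Lemma~\ref{lem:perm}\,(iv). Using word length on the subgroup generated by
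$S$, put
\[
\psi_i(\omega)=\min_g\bigl(\varphi_{gi}(g\omega)+|g|/L\bigr).
\]
Only elements with $|g|\le L$ matter here. We have $\psi_i\le\varphi_i$,
$\max_i\psi_i=1$, and $|\psi_{si}(s\omega)-\psi_i(\omega)|\le 1/L$ for $s\in S$.

For $1\le k\le N$ let $U_k$ be the set of $\omega$ for which the $k$-th largest of
the numbers $\psi_i(\omega)$ exceeds the next one by more than $2/L$. At most $N$
of these numbers are non-zero, so the $U_k$ cover $\Omega$. They are Borel, and
open in the compact case. For $\omega\in U_k$ let $D(\omega)$ consist of the $k$
indices with the largest values. If $\omega,s\omega\in U_k$, then
$D(s\omega)=sD(\omega)$. Hence an $S$-path in $U_k$ from $\omega$ to
$\gamma\omega$ forces $D(\gamma\omega)=\gamma D(\omega)$. Only finitely many
indices occur and their stabilizers are finite. This leaves finitely many
possibilities for $\gamma$.
\end{proof}

\section{A flow space associated to a flag}\label{sec:flow}

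\begin{summary*}
We define a flow space $\FS_\bd$ with a proper $\Gamma$-action. It fibers over a
space $Y_\bd$ of flags with conformal structures. Each fiber has a flat direction,
which the flow preserves, and a unipotent direction, which the flow contracts
(Proposition~\ref{prop:flow}).
\end{summary*}

From now on we use the following convention. Complex factors can be excluded
because $\GL_n(\mathbb C)$ is a closed subgroup of $\GL_{2n}(\IR)$.

\begin{convention}
Let
\begin{itemize}
\item $k_1,\dots,k_r$ be local fields, each real or non-archimedean;
\item $G=\prod_v\GL_n(k_v)$;
\item $\Gamma$ be a discrete subgroup of $G$;
\item $Z_0$ be the $\Gamma$-space from Lemma~\ref{lem:universal}.
\end{itemize}
\end{convention}

A \emph{norm} on a finite dimensional $k_v$-vector space $E$ is a Euclidean norm
if $k_v=\IR$, and an ultrametric norm otherwise. The group $\GL(E)$ acts properly
on the space of norms. The space $\calb(E)$ of norms modulo scaling is the
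symmetric space or the Bruhat--Tits building of $\operatorname{PGL}(E)$,
see~\cite{GI}. It is a proper $\operatorname{CAT}(0)$-space of finite dimension.

A \emph{flag} consists of a chain
$0=V_{v,0}\subsetneq\dots\subsetneq V_{v,p_v}=k_v^n$ for each $v$. Its
\emph{blocks} are the quotients $E_{v,i}=V_{v,i}/V_{v,i-1}$, and its \emph{type}
$\bd$ is the list of their dimensions. We write $p=\sum_vp_v\le rn$ for the number
of blocks and $\Fl_\bd$ for the compact space of flags of type $\bd$. A
\emph{splitting} of a flag is a choice of a complement of $V_{v,i-1}$ in $V_{v,i}$
for all $v,i$. The unipotent radical of the stabilizer of the flag acts simply
transitively on the splittings.

\begin{definition}[The flow space]
A point of $Y_\bd$ is a flag of type $\bd$ together with a point of $\calb(E)$ for
each of its blocks $E$. A point of $\FS_\bd$ is a flag of type $\bd$ together with
a splitting and a norm on each block. Let $\pi\colon\FS_\bd\to Y_\bd$ be the
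forgetful map. The flow $\Phi_t$ keeps the flag and the splitting, and multiplies
the norm on $E_{v,i}$ by $e^{it}$.
\end{definition}

The space $Y_\bd$ is locally compact and finite dimensional, and $\pi$ is a
locally trivial bundle. The flow preserves its fibers and commutes with $G$. A
point of $\FS_\bd$ determines a norm on each $k_v^n$, namely the orthogonal sum of
the norms on the blocks. Hence $\Gamma$ acts properly on $\FS_\bd$. In terms of
these norms, $\Phi$ moves along a geodesic whose end point determines the flag.

If $x,x'$ lie in the same fiber of $\pi$, their norms on the blocks differ by
factors $e^{a_{v,i}}$. Put
\[
A(x,x')=\max_{v,i}|a_{v,i}| .
\]
Thus $A$ is pulled back from the maximum metric on $\IR^p$.

Next we use the norms of $x$ to define a metric $\delta_x$ on the space of
splittings. It is the maximum over $v$ of the following metrics; we suppress $v$
from the notation.
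\begin{itemize}
\item Let $k_v=\IR$. The tangent space at a splitting is
$\bigoplus_{i<j}\Hom(E_j,E_i)$. We take the Carnot--Carath\'eodory metric of the
subbundle $\bigoplus_i\Hom(E_{i+1},E_i)$ with its Hilbert--Schmidt norm.
\item Let $k_v$ be non-archimedean. Write the unipotent element that takes one
splitting to another as a block matrix $(u_{ij})$ with respect to the first. Their
distance is $\max_{i<j}\|u_{ij}\|^{1/(j-i)}$. The matrices for which this number
is at most $\rho$ form a subgroup, so we obtain an ultrametric.
\end{itemize}
For $x',x''$ in the fiber of $x$ we write $\delta_x(x',x'')$ for the distance
between their splittings. The functions $A$ and $\delta$ are continuous and
$G$-invariant.

\begin{lemma}\label{lem:geometry}
There are constants $c,Q\ge1$ depending only on $G$ such that:
\begin{enumerate}[(i)]
\item $\delta_{x'}\le e^{2A(x,x')}\delta_x$;
\item for $\rho>0$ and $L\ge1$, a $\delta_x$-ball of radius $L\rho$ contains at
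most $(cL)^Q$ points with mutual distances greater than $\rho$;
\item if $K\subseteq\FS_\bd$ is compact and $L>0$, the set of $x'$ with
$A(x,x')\le L$ and $\delta_x(x,x')\le L$ for some $x\in K$ in the same fiber is
compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Passing from $x$ to $x'$ multiplies the norm on $\Hom(E_j,E_i)$ by $e^{a_i-a_j}$.
This gives~(i). The metric $\delta_x$ is invariant under the unipotent radical.
In a real factor the Haar measure of a ball is a constant times a fixed power of
its radius. In a non-archimedean factor choose orthogonal bases of the blocks.
Then a ball is a product of discs in $k_v$, one for each matrix entry, and the
same holds up to a factor bounded in terms of $k_v$ and $n$. So (ii) follows by
comparing volumes. Assertion (iii) holds because $\pi$ is locally trivial and the
balls of $\delta_x$ are compact.
\end{proof}

\begin{proposition}[The flow estimate]\label{prop:flow}
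For $x,x'$ in the same fiber of $\pi$ and $t\in\IR$,
\[
A(\Phi_tx,\Phi_tx')=A(x,x'),\qquad
\delta_{\Phi_tx}(\Phi_tx,\Phi_tx')=e^{-t}\,\delta_x(x,x').
\]
\end{proposition}

\begin{proof}
The flow rescales the norms of $x$ and $x'$ by the same factors. It does not
change the splittings, and it multiplies the norm on $\Hom(E_j,E_i)$ by
$e^{-(j-i)t}$.
\end{proof}

\section{Long and thin covers}\label{sec:thin}

\begin{summary*}
We bound $\mult(Z_0\times Y_\bd)$. After flowing for a long time $T$, we cut each
orbit into finite boxes that are long in the flat direction and thin in the
unipotent direction. It is essential that the thickness $\rho_q$ of these boxes
does not depend on $T$.
\end{summary*}

\begin{theorem}\label{thm:thin}
The number $\mult(Z_0\times Y_\bd)$ is bounded by a constant depending only
on~$G$.
\end{theorem}

The main work is contained in the following statement. Put
$D=\lfloor(6c)^Q\rfloor+1$.

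\begin{proposition}\label{prop:boxes}
Let $\Omega\subseteq Z_0\times Y_\bd$ be an invariant zero dimensional subspace
and let $K\subseteq Y_\bd$ be compact. For every $S$ there is a family of open
subsets of $\Omega$, of multiplicity at most $10^pD$, that is $S$-long at all
points lying over $K$.
\end{proposition}

\begin{proof}
Choose a clopen set $\Omega'\subseteq\Omega$ that contains all points over $SK$
and lies over a compact subset of $Y_\bd$. Using finitely many local sections of
$\pi$ and a clopen partition, lift the projection $\Omega'\to Y_\bd$ to a
continuous map $x_0\colon\Omega'\to\FS_\bd$ with relatively compact image. For a
number $T$ to be fixed below, put $x(\omega)=\Phi_Tx_0(\omega)$.

Let $\omega$ and $\gamma\omega$ lie in $\Omega'$. Then $\gamma^{-1}x(\gamma\omega)$
lies in the fiber of $x(\omega)$. As the action is free, this places all points of
$\Gamma\omega\cap\Omega'$ in one fiber. We use this to define $A(\omega,\omega')$
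and $\delta_\omega(\omega',\omega'')$ for points of $\Omega'$ in a common orbit.
By compactness and Proposition~\ref{prop:flow} there is $R\ge1$, independent of
$T$, such that
\begin{equation}\label{eq:estimate}
A(\omega,s\omega)\le R,\quad \delta_\omega(\omega,s\omega)\le Re^{-T}
\qquad\text{if }s\in S\text{ and }\omega,s\omega\in\Omega'.
\end{equation}
Set
\[
\Lambda=e^{10R},\qquad q=8^p\lfloor(6c\Lambda^4)^Q\rfloor+1,\qquad
\rho_k=(100\Lambda^2)^{-k}\quad(k\ge1),
\]
and now fix $T$ with $2\Lambda Re^{-T}<\rho_q/2$. By
Lemma~\ref{lem:geometry}\,(i) we have $\delta_{\omega'}\le\Lambda\delta_\omega$
whenever $A(\omega,\omega')\le5R$. By Lemma~\ref{lem:geometry}\,(iii) and
properness, bounds on $A(\omega,\gamma\omega)$ and
$\delta_\omega(\omega,\gamma\omega)$ confine $\gamma$ to a finite set.

In each step below we name a closed set of \emph{required} pairs and a larger open
set of \emph{allowed} pairs. We then work with a clopen set of pairs between the
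two. When a graph is wanted, we intersect this set with its inverse and remove
the diagonal. When one of finitely many points $\gamma\omega$ has to be selected,
we take the first $\gamma$ in a fixed enumeration of $\Gamma$. Consequently all
the data constructed below, expressed by group elements, are locally constant.

\smallskip\emph{Step 1: Markers.}
Require a pair $(\omega,\omega')$ in $\Omega'$ if $A(\omega,\omega')\le R$ and one
of $\delta_\omega(\omega,\omega')$, $\delta_{\omega'}(\omega,\omega')$ is at most
$1$. Allow it if $A(\omega,\omega')<2R$ and both numbers are less than $2\Lambda$.
Choose a clopen maximal independent set by Lemma~\ref{lem:greedy}, and call its
points \emph{markers}. Assign each marker to itself and each other point of
$\Omega'$ to an adjacent marker.

Define a second graph on the markers. Require $(m,m')$ if $A(m,m')\le3R$ and one
of the two $\delta$-distances is at most $5\Lambda^2$. Allow it if $A(m,m')<4R$
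and both are less than $6\Lambda^3$. The neighbors of $m$ fall into $8^p$ groups,
each of $A$-diameter at most $R$. Within a group they have mutual
$\delta_m$-distances greater than $1/\Lambda$, by independence. So the degrees are
less than $q$ by Lemma~\ref{lem:geometry}\,(ii). Color the markers properly with
the numbers $1,\dots,q$, which we call \emph{stages}.

Suppose that $\omega,\omega'$ are assigned to distinct markers $m,m'$ of the same
stage, and that $A(m,m')\le3R$. Then
\begin{equation}\label{eq:markers}
\delta_m(\omega,\omega')>5\Lambda^2-2\Lambda-2\Lambda^2>1 .
\end{equation}

\smallskip\emph{Step 2: Clusters.}
Consider the points assigned to a marker $m$ of stage $k$, with the pseudometric
$\delta_m$. Require pairs at distance at most $\rho_k$, and allow pairs at distance
less than $2\rho_k$. Choose a clopen maximal independent set of \emph{centers}.
Assign each center to itself and each other point to an adjacent center. The
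points assigned to one center form a \emph{cluster} $C$. It has marker $m(C)=m$,
stage $k$ and $\delta_m$-diameter less than $4\rho_k$.

Among the centers belonging to $m$, require pairs at distance at most $5\rho_k$,
and allow pairs at distance less than $6\rho_k$. This graph has degrees less than
$D$. We color it properly with $D$ \emph{colors}, and give each cluster the color
of its center. Together with~\eqref{eq:markers} this yields, for distinct clusters
$C,C'$ of the same stage $k$ and the same color,
\begin{equation}\label{eq:clusters}
A(m(C),m(C'))\le3R\quad\Longrightarrow\quad\delta_{m(C')}(C,C')>\rho_k .
\end{equation}

\smallskip\emph{Step 3: Boxes.}
We merge clusters into \emph{boxes}, separately for each color, going through the
stages $k=1,\dots,q$. Every box $B$ is founded by a cluster and keeps the marker
$m(B)$ of that cluster.

At stage $k$ consider pairs $(b,z)$, where $b$ lies in a box $B$ that exists at the
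beginning of this stage and $z$ lies in a cluster $C$ of stage $k$ of the same
color. Require $(b,z)$ if
\[
A(m(B),m(C))\le R\quad\text{and}\quad\delta_{m(C)}(b,z)\le\rho_k ,
\]
and allow it if these two numbers are less than $2R$ and $2\rho_k$, respectively.
If the chosen clopen set contains a pair $(b,z)$ with $z\in C$, select one such
pair, starting from the center of $C$, and add all of $C$ to the box of $b$.
Otherwise $C$ founds a new box.

In the end the boxes partition $\Omega'$. Every point of $B$ has $A$-distance less
than $4R$ from $m(B)$. After stage $k$ an older box $B$ lies in the
$6\Lambda\rho_k$-neighborhood of its previous state, measured with
$\delta_{m(B)}$. So its total growth after stage $l$ is less than
$7\Lambda\rho_{l+1}$. In particular, boxes are finite, and only finitely many
group elements relate two points of a box.

We claim that distinct boxes $B,B'$ of the same color satisfy
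\begin{equation}\label{eq:boxes}
A(m(B),m(B'))\le R\quad\Longrightarrow\quad
\max\{\delta_{m(B)}(B,B'),\delta_{m(B')}(B,B')\}>\rho_q/2 .
\end{equation}
We may assume that $B'$ was founded at stage $l$ by the cluster $C'$, and that $B$
was founded no later. Measure distances with $\delta_{m(B')}$. The part of $B$ that
existed before stage $l$ has distance greater than $\rho_l$ from $C'$, since $C'$
was not added to any box. A cluster of stage $l$ contained in $B$ has its marker
within $A$-distance $3R$ of $m(C')$. By~\eqref{eq:clusters} it too has distance
greater than $\rho_l$ from $C'$. At the end of stage $l$ we have $B'=C'$. After
that each of the two boxes grows by less than $7\Lambda^2\rho_{l+1}<\rho_l/4$.
This proves~\eqref{eq:boxes}.

\smallskip\emph{Step 4: The cover.}
Let $\omega\in\Omega'$ and consider the boxes that meet $S\omega$.
By~\eqref{eq:estimate} their markers are within $A$-distance $5R$ of $\omega$. The
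distance between two of them, measured at the marker of either, is therefore at
most $2\Lambda Re^{-T}<\rho_q/2$. By~\eqref{eq:boxes}, those of a given color have
markers with mutual $A$-distances greater than $R$. Hence at most $10^pD$ boxes
meet $S\omega$.

Let $I$ be the $\Gamma$-set of non-empty finite subsets of $\Gamma$. For a box
$B\subseteq\Gamma\omega$ put $[B,\omega]=\{g\mid g^{-1}\omega\in B\}\in I$. Then
$[B,s\omega]=s[B,\omega]$. Define
\[
O_i=\{\omega\in\Omega'\mid i=[B,\omega]\text{ for some box $B$ that meets }
S\omega\}.
\]
These sets are open, because the construction is locally constant. The family has
multiplicity at most $10^pD$. If $\omega$ lies over $K$ and $B$ is its box, then
$s\omega\in O_{s[B,\omega]}$ for all $s\in S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
By Lemmas~\ref{lem:urysohn} and~\ref{lem:perm}\,(iii) it suffices to bound
$\mult(\Omega)$ for $\Omega$ as in Proposition~\ref{prop:boxes}. Given $S$, exhaust
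$Y_\bd$ by compact sets $K_j$ with $SK_j\subseteq\operatorname{int}K_{j+1}$, where
$K_j=\emptyset$ for $j\le0$. Apply the proposition to $K_{j+1}$, and restrict the
resulting family to the part of $\Omega$ over the open set
$\operatorname{int}K_{j+2}-K_{j-1}$. It remains $S$-long at the points over
$K_{j+1}-K_j$. Each point of $Y_\bd$ lies in at most three of these open sets. So
the disjoint union of the families is an $S$-long cover of multiplicity at most
$3\cdot10^pD$.
\end{proof}

\section{Measures on projective spaces}\label{sec:measures}

\begin{summary*}
A probability measure on a projective space determines either a norm up to scaling
or a bounded number of subspaces. After a partition into finitely many invariant
pieces, both assignments are continuous.
\end{summary*}

Put $\tau_n=1/n$ and $\tau_{d-1}=\tau_d^2/4$. Let $E$ be a $k_v$-vector space with
$1\le\dim E\le n$, and let $\mu\in\Prob(\IP E)$. A subspace $0\ne V\subsetneq E$ is
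\emph{heavy} if $\mu(\IP V)\ge\tau_{\dim V}$. We call $\mu$ \emph{light} if it has
no heavy subspace. The convex function in the next proof is familiar from
statistics, see~\cite{KT}.

\begin{lemma}\label{lem:light}
There is a continuous $\GL(E)$-equivariant map from the space of light measures to
$\calb(E)$.
\end{lemma}

\begin{proof}
We may assume that $\dim E\ge2$. Fix a norm $\|\cdot\|_*$. Represent each point of
$\calb(E)$ by the norm that induces the same norm as $\|\cdot\|_*$ on the top
exterior power. Put
\[
F_\mu(\|\cdot\|)=\int_{\IP E}\log\frac{\|w\|}{\|w\|_*}\,d\mu([w]).
\]
A different choice of $\|\cdot\|_*$ changes $F_\mu$ by an additive constant.

A geodesic ray in $\calb(E)$ is obtained from an orthogonal decomposition
$E=E_1\oplus\dots\oplus E_l$ with $l\ge2$, by multiplying the norm on $E_j$ by
$e^{\lambda_jt}$. Here $\lambda_1<\dots<\lambda_l$ and $\sum\lambda_j\dim E_j=0$.
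Along the ray $\log\|w\|$ is convex. Its slope at infinity is $\lambda_j$, where
$j$ is the largest index for which $w$ has a non-zero component. Put
$V_j=E_1\oplus\dots\oplus E_j$. If $\mu$ is light, then
$\mu(\IP V_j)<1/n\le\dim V_j/\dim E$ for $j<l$. So $F_\mu$ is convex with slope at
infinity
\[
\lambda_l-\sum_{j<l}(\lambda_{j+1}-\lambda_j)\mu(\IP V_j)
>\lambda_l-\sum_{j<l}(\lambda_{j+1}-\lambda_j)\frac{\dim V_j}{\dim E}=0 .
\]
The sublevel sets of $F_\mu$ are thus closed convex sets containing no ray, hence
compact.

If $\mu_k\to\mu$, then $F_{\mu_k}\to F_\mu$ uniformly on compact sets. By
convexity the sets $\{F_{\mu_k}\le\min F_{\mu_k}+1\}$ eventually stay in a fixed
compact set. Therefore the non-zero measure with density
$\max\{0,\min F_\mu+1-F_\mu\}$ with respect to the volume of $\calb(E)$ depends
continuously on $\mu$, and has locally uniformly bounded support. Send $\mu$ to its
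barycenter in the $\operatorname{CAT}(0)$-space $\calb(E)$. The barycenter is
continuous and equivariant~\cite{St}.
\end{proof}

Suppose now that $\mu$ is not light. Let $d(\mu)$ be the least dimension of a heavy
subspace, and let $\calh(\mu)$ be the set of heavy subspaces of that dimension.
With $\tau=\tau_{d(\mu)}$ put
\[
w_\mu(V)=\lfloor2\mu(\IP V)/\tau-1\rfloor,\qquad
w(\mu)=\sum_{V\in\calh(\mu)}w_\mu(V).
\]
A subspace $V$ of dimension $d(\mu)$ is heavy if and only if $w_\mu(V)\ge1$.

\begin{lemma}\label{lem:heavy}
We have $|\calh(\mu)|<2/\tau$ and $w(\mu)<4/\tau^2$. On the set of measures with
given values of $d(\mu)$, $|\calh(\mu)|$ and $w(\mu)$, the finite subset
$\calh(\mu)$ of the Grassmannian depends continuously on $\mu$.
\end{lemma}

\begin{proof}
By minimality of $d(\mu)$, the projectivized intersection of two distinct members
of $\calh(\mu)$ has measure at most $\tau^2/4$. Suppose there are
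$k=\lceil2/\tau\rceil$ members. Then $2\le k\tau<3$, and their union has measure at
least $k\tau-(k\tau)^2/8\ge3/2$. This is impossible. Both bounds follow.

Let $\mu_k\to\mu$ within the given set. It suffices to show that every subsequence
has a further subsequence along which $\calh(\mu_k)\to\calh(\mu)$. So we may
enumerate the members of $\calh(\mu_k)$ and assume that each of them converges and
has a weight independent of $k$. Suppose that exactly $j\ge1$ of them, say
$V_{k,1},\dots,V_{k,j}$, converge to $V$. Since $j<2/\tau$,
\[
\mu(\IP V)\ge\limsup_k\mu_k\Bigl(\bigcup_l\IP V_{k,l}\Bigr)
\ge\limsup_k\sum_l\mu_k(\IP V_{k,l})-(j-1)\tau/4 .
\]
It follows that $w_\mu(V)\ge\sum_lw_{\mu_k}(V_{k,l})$. In particular
$V\in\calh(\mu)$. Now $w(\mu)=w(\mu_k)$ shows that every member of $\calh(\mu)$ is
such a limit, and $|\calh(\mu)|=|\calh(\mu_k)|$ shows that $j=1$ for each of them.
\end{proof}

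\section{Amenable actions have long covers}\label{sec:amenable}

\begin{summary*}
A uniformly amenable space over $\Fl_\bd$ maps almost equivariantly to a compact
space $X_\bd$ of measures on the blocks. Where these measures are light,
Theorem~\ref{thm:thin} applies. Elsewhere the flag can be refined. This gives
Theorem~\ref{thm:amenable} by induction.
\end{summary*}

Let $\Fl$ be the space of complete flags. It is the quotient of $G$ by a closed,
cocompact, solvable subgroup. Hence the action of the discrete subgroup $\Gamma$
on $\Fl$ is amenable~\cite[Theorem~5.4.1]{BO}. The action on $\Prob(\Fl)$ is then
amenable as well: use the maps $\nu\mapsto\int m_\xi\,d\nu(\xi)$.

Let $W_\bd$ be the space of flags of type $\bd$ together with a probability measure
on $\IP E$ for each block $E$. Put
\[
X_\bd=Z_0\times\Prob(\Fl)\times W_\bd .
\]
This is a compact amenable $\Gamma$-space. It is a locally trivial bundle over
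$Z_0\times\Fl_\bd$ with convex fibers, and $\Gamma$ acts affinely on the fibers.

\begin{lemma}\label{lem:compare}
Let $\Omega$ be a uniformly amenable $\Gamma$-space with a $\Gamma$-map
$h\colon\Omega\to Z_0\times\Fl_\bd$. If $\mult(X_\bd)\le N$, then for every $S$ the
space $\Omega$ has a finite $S$-long cover of multiplicity at most $N$.
\end{lemma}

\begin{proof}
Choose a metric on $X_\bd$, and take $\eta$ and $(O_i)$ from
Lemma~\ref{lem:perm}\,(iv). By compactness there is $\e\in(0,1)$ such that
$(1-\e)w+\e w'$ and $(1-\e)w+\e w''$ have distance less than $\eta$ whenever
$w,w',w''$ lie in one fiber. A partition of unity provides a continuous section
$\sigma\colon Z_0\times\Fl_\bd\to X_\bd$. Choose $m$ for $S$ and $\e$, and put
\[
f(\omega)=\sum_{\gamma\in\Gamma}m_\omega(\gamma)\cdot
\gamma\sigma(\gamma^{-1}h(\omega)).
\]
This is a convex combination in the fiber over $h(\omega)$, and $f$ is continuous.
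The points $f(s\omega)$ and $sf(\omega)$ are convex combinations of the same points
$\gamma\sigma(\gamma^{-1}h(s\omega))$, with the weights $m_{s\omega}$ and
$sm_\omega$. So their distance is less than $\eta$ for $s\in S$. Hence
$(f^{-1}(O_i))$ is an $S$-long cover.
\end{proof}

\begin{theorem}\label{thm:amenable}
For every type $\bd$, the number $\mult(X_\bd)$ is bounded by a constant depending
only on $G$.
\end{theorem}

\begin{proof}
We use downward induction on the number $p\le rn$ of blocks. We partition $X_\bd$
into invariant subspaces, whose number is bounded in terms of $G$. By
Lemma~\ref{lem:perm}\,(iii) it suffices to bound $\mult$ on each of them.

The first subspace consists of the points at which the measures on all blocks are
light. It has a $\Gamma$-map to $Z_0\times Y_\bd$, by Lemma~\ref{lem:light} applied
in local trivializations. So Theorem~\ref{thm:thin} and Lemma~\ref{lem:perm}\,(i)
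give a bound. For complete flags this subspace is all of $X_\bd$, which starts the
induction.

For any other point let $E$ be the first block, in a fixed ordering of the pairs
$(v,i)$, whose measure $\mu$ is not light. We partition these points according to
the position of $E$ and the values of $d(\mu)$, $|\calh(\mu)|$ and $w(\mu)$. Let
$\Sigma$ be one of the resulting invariant subspaces. Let $\widetilde\Sigma$ be the
space of pairs consisting of a point of $\Sigma$ and a subspace $V\in\calh(\mu)$.
By Lemma~\ref{lem:heavy} the projection $\widetilde\Sigma\to\Sigma$ is a covering
with fewer than $2/\tau_1$ sheets.

Inserting $V$ into the flag defines a $\Gamma$-map
$\widetilde\Sigma\to Z_0\times\Fl_{\bd'}$, where $\bd'$ is a type with $p+1$
blocks. Moreover $\widetilde\Sigma$ is uniformly amenable, because it maps to
$X_\bd$. By Lemmas~\ref{lem:compare} and~\ref{lem:perm}\,(ii),
\[
\mult(\Sigma)\le(2/\tau_1)\cdot\mult(\widetilde\Sigma)
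\le(2/\tau_1)\cdot\mult(X_{\bd'}).
\]
The right hand side is bounded by induction.
\end{proof}

\section{Amenable actions of linear groups are hyperfinite}\label{sec:proof}

Let $\bd$ be the type of the trivial flag, so that $\Fl_\bd$ is a point. Let $N$ be
the bound for $\mult(X_\bd)$ from Theorem~\ref{thm:amenable}. By
Lemmas~\ref{lem:universal} and~\ref{lem:compare}, every free, zero dimensional,
uniformly amenable $\Gamma$-space has finite $S$-long covers of multiplicity at
most $N$ for all $S$.

\subsection{Proof of the Main Theorem}

(i) Choose countably many Borel maps to $\Prob(\Gamma)$ that witness uniform
amenability. There is a countable invariant Boolean algebra of Borel sets that
separates points and contains the preimages, under these maps, of a countable
basis of $\Prob(\Gamma)$. It generates a zero dimensional separable metrizable
topology whose open sets are Borel. With this topology we have a free, uniformly
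amenable $\Gamma$-space. By Lemma~\ref{lem:convert} the Borel asymptotic dimension
is less than $N$. Actions of finite Borel asymptotic dimension are hyperfinite
by~\cite[Section~7]{CJMST}.

(ii) By Lemma~\ref{lem:urysohn}, $Z$ is the union of $\dim Z+1$ invariant subspaces
of dimension at most zero. Each of them is free and uniformly amenable. So
$\mult(Z)\le N(\dim Z+1)$ by Lemma~\ref{lem:perm}\,(iii). Now apply
Lemmas~\ref{lem:perm}\,(iv) and~\ref{lem:convert}. \qed

\subsection{Proof of Corollary~\ref{cor:equiv}}

By the Main Theorem the first condition implies the second, and the second implies
the third by~\cite{CJMST}. The third clearly implies the fourth. A free action
satisfying the fourth is amenable with respect to every quasi-invariant measure.
It is therefore amenable by~\cite[Theorem~3.3.7]{ADR}. \qed

\subsection{Proof of Corollary~\ref{cor:flags}}

The action of $\Gamma=\GL_n(\IZ)$ on $\Fl$ is not free, so we sort points by their
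stabilizers. Let $H\le\Gamma$ be the stabilizer of a flag, and let $\mathbf H$ be
its Zariski closure. This group is defined over $\IQ$ and fixes the flag, so
$H=\Gamma\cap\mathbf H$. In particular, only countably many groups $H$ occur.

Let $\mathbf N$ be the normalizer of $\mathbf H$. Then $\Gamma\cap\mathbf N$ is the
normalizer of $H$ in $\Gamma$. In a faithful rational representation of the linear
algebraic $\IQ$-group $\mathbf N/\mathbf H$, the image of $\Gamma\cap\mathbf N$
preserves a lattice~\cite[\S7]{Bo}. Hence $\Gamma_H=(\Gamma\cap\mathbf N)/H$ embeds
into some $\GL_m(\IZ)$.

The group $\Gamma_H$ acts freely on the Borel set $\Fl_H$ of flags with stabilizer
exactly $H$. Its orbits are the intersections of $\Gamma$-orbits with $\Fl_H$.
There is a $(\Gamma\cap\mathbf N)$-equivariant map $\Gamma\to\Gamma_H$. Pushing
measures forward along it shows that the action of $\Gamma_H$ on $\Fl_H$ is
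uniformly amenable. By the Main Theorem this action is hyperfinite.
Hyperfiniteness passes from a Borel set to its saturation, and to countable
disjoint unions of invariant Borel sets~\cite[Section~1]{JKL}. The corollary
follows. \qed

\end{document}
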